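\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\const}{\mathrm{const}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
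\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}

\title{Twisted Traces and Compactness of Hecke Operators\\ for Complex Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple complex group and $C$ a smooth projective complex curve of genus at least two. We prove that the Hecke operators of the analytic Langlands correspondence are commuting compact normal operators on $L^2(\mathrm{Bun}_G)$, as conjectured by Etingof, Frenkel and Kazhdan. For $G=\PGL_n$ we also show that their common kernel is zero, so they have an orthonormal eigenbasis with finite multiplicities. Along the way we prove that compactly supported half-densities on the stack $\mathrm{Bun}_G$ are square-integrable, as predicted by Braverman and Kazhdan. The main tool is a degree-lowering argument for twisted traces, similar to one in the work of Etingof and Stryker on short star-products.
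\end{abstract}

\maketitle

\section{Introduction}

This paper is about the spectrum of the Hecke operators which underlie the analytic Langlands correspondence of Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2}.

Namely, let $G$ be a connected simple algebraic group over $\C$, and let $C$ be a smooth connected projective complex curve of genus $g\ge2$. Let $X$ be the moduli space of regularly stable $G$-bundles on $C$, and $L^2(X)$ the Hilbert space of half-densities on it. A point $x\in C$ and a dominant coweight $\lambda$ define a Hecke operator $H_{\lambda,x}$. The value of $H_{\lambda,x}\psi$ at a bundle $E$ is the integral of $\psi$ over the modifications of $E$ of type $\lambda$ at $x$. Modifications of a stable bundle need not be stable, so this integral is improper, and even the boundedness of $H_{\lambda,x}$ is unclear. The spectral side of the correspondence rests on the following {\it compactness conjecture} (see \cite{EFK2} and the survey \cite{BK}).

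\begin{Conjecture}\label{conj}
The operators $H_{\lambda,x}$ with $\lambda\ne0$ are commuting compact normal operators on $L^2(X)$, and their common kernel is zero.
\end{Conjecture}

The conjecture is stated in \cite{EFK2} over any local field, and for curves with parabolic points. It was proved for $\PGL_2$ on $\mathbb P^1$ with parabolic points in \cite{EFK3}, and for $\PGL_2$ on a complex curve of genus one with parabolic points in \cite{Kl}. Both proofs use explicit formulas for the operators. To our knowledge, no case of genus $g\ge2$ was known.

A companion conjecture of Braverman and Kazhdan \cite{BK} says that Schwartz half-densities on the {\it stack} of all bundles give square-integrable half-densities on $X$. Results on this and related convergence questions in rank two, over non-archimedean fields, are due to Kazhdan and Polishchuk \cite{KP1,KP2}.

Our first main result is that compactly supported half-densities on the stack are square-integrable, for all $G$ and all $g\ge 2$ (Theorem~\ref{L2}). Our second main result is that the $H_{\lambda,x}$, $\lambda\neq0$, are commuting compact normal operators, again for all $G$ and all $g\ge2$ (Theorem~\ref{compact}). For $G=\PGL_n$ we also prove that the common kernel is zero, so Conjecture~\ref{conj} holds in full (Theorem~\ref{pgl}). This supplies the compactness hypothesis in the description of Hecke eigenvalues for $\PGL_n$ through opers with real monodromy given in \cite{EFK2}. We do not prove that the common kernel is zero for other groups, and we do not treat other local fields or parabolic points.

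The method has an analog in a different subject. Etingof and Stryker \cite{ES}, following an idea of Kontsevich, encode short star-products by {\it twisted traces}, that is, functionals satisfying $T(ab)=T(b\sigma(a))$ for an automorphism $\sigma$. Such a trace is controlled by a bounded piece of the filtration. Indeed, the twisted identity expresses its value on an element of high degree as $\mu$ times the same value plus terms of lower degree, and one then divides by $1-\mu$ \cite[Section~4.2.2]{ES}.

We run a similar argument on the stack of bundles, filtered by the dimension of the automorphism group. Near a very unstable bundle, evaluation of half-densities at a stable bundle is a twisted trace, and $\mu<1$ exactly because $g\ge2$. Lowering the degree shows that a single half-density $\Phi$ dominates all the compactly supported ones. Hecke operators preserve this class, so they send $\Phi$ to something bounded by a multiple of $\Phi$, and boundedness follows. The tail of the same geometric series is small, and this gives compactness.

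Two ingredients are borrowed. The contracting charts near unstable bundles are those of Drinfeld and Gaitsgory \cite{DG}. The computation of discrepancies through generic arcs follows the approach of \cite{ELM}.

Section~\ref{s2} recalls half-densities, Hecke operators and the filtration of the stack. Section~\ref{s3} contains the twisted trace argument and the proof of square-integrability. Section~\ref{s4} proves boundedness and compactness, and then treats $\PGL_n$.

\section{Preliminaries}\label{s2}

\subsection{Half-densities on the stack of bundles}

A complex line $L$ gives oriented real lines $|L|^s$. Densities on a complex manifold $Y$ are sections of $|K_Y|^2$, and half-densities are sections of $|K_Y|$. Supports are taken in the classical topology. Functions on $X$ are considered up to null sets, and nonnegative ones may take the value $+\infty$.

Let $\B$ be the smooth stack of $G$-bundles on $C$. Its canonical bundle $\K$ has fiber $\det R\Gamma(C,\ad E)$ at $E$. The regularly stable bundles, i.e., the stable ones whose automorphism group is the center $Z(G)$, form a dense open substack \cite{Fa1}. Its coarse moduli space is the smooth variety $X$.

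\begin{Definition}
A {\it chart} is a smooth morphism $f\colon Y\to\B$ from a smooth, possibly disconnected, variety. A {\it weight} on it is a continuous, nonnegative, compactly supported section $\varphi$ of
\[
|K_Y|^2\otimes f^*|\K|^{-1}=|K_{Y/\B}|^2\otimes f^*|\K| .
\]
\end{Definition}

For $E\in X$ let $Y_E=Y\times_\B\{E\}$. For any nonnegative Borel section $\varphi$ of the above bundle put
\[
(f_*\varphi)(E)=\int_{Y_E}\varphi .
\]
This is a nonnegative half-density on $X$. When $\varphi$ is a weight, we call $f_*\varphi$ a {\it test half-density}. It is lower semicontinuous, but it is not yet clear that it is finite almost everywhere, since $Y_E\to Y$ is not proper. By Tonelli's theorem, pushforwards can be computed in stages, and for every nonnegative half-density $\psi$ on $X$,
\begin{equation}\label{pairing}
\int_X\psi\cdot f_*\varphi=|Z(G)|\int_Y f^*\psi\cdot\varphi .
\end{equation}

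\begin{Lemma}\label{change}
Let $f\colon Y\to\B$ and $\pi\colon U\to\B$ be charts with weights $\varphi$ and $\varphi_0$. Suppose that every bundle in $f(\supp\varphi)$ is isomorphic to $\pi(u)$ for some $u$ with $\varphi_0(u)>0$. Then there is a weight $\widetilde\varphi$ on $Y\times_\B U$, supported over $\{\varphi_0>0\}$, whose pushforward to $Y$ is $\varphi$. For every Borel function $a\ge0$ on $Y$,
\[
f_*(a\varphi)=\pi_*\,\pr_{U*}(a\widetilde\varphi),\qquad\text{and}\qquad \pr_{U*}\widetilde\varphi\le\const\cdot\varphi_0 .
\]
In particular, $f_*\varphi\le\const\cdot\pi_*\varphi_0$. If $\varphi$ is smooth, then $\widetilde\varphi$ can be chosen smooth.
\end{Lemma}

\begin{proof}
Both projections of $Y\times_\B U$ are submersions. Choose a smooth nonnegative density $\eta$ along the fibers of $\pr_Y$, with compact support lying over $\{\varphi_0>0\}$, whose fiber integral $s$ is positive on $\supp\varphi$. Take $\widetilde\varphi=\eta\varphi/s$. Then $\pr_{U*}\widetilde\varphi$ is continuous and has compact support inside $\{\varphi_0>0\}$.
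\end{proof}

\subsection{Schubert varieties}\label{schubert}

Let $\Gr=G((t))/G[[t]]$ be the affine Grassmannian, and $\Gr^\lambda$ the $G[[t]]$-orbit of $t^\lambda$. It has dimension $\ell(\lambda)=\sum_{\alpha>0}\alpha(\lambda)$. A point $a\in\Gr$ defines a lattice $L_a=\mathrm{Ad}(a)L_0$, where $L_0=\g[[t]]$. Let $\cL$ be the line bundle with fibers
\[
\cL_a=\det(L_0/L)\otimes\det(L_a/L)^{-1},
\]
where $L$ is any lattice contained in $L_0\cap L_a$.

We have $T_a\Gr=\g((t))/L_a$ and $T_a\Gr^\lambda=L_0/(L_0\cap L_a)$. The residue of the Killing form is a perfect pairing between $L_0/(L_0\cap L_a)$ and $L_a/(L_0\cap L_a)$. Its determinant gives a nowhere vanishing $G[[t]]$-invariant section $c_\lambda$ of $K_{\Gr^\lambda}^2\otimes\cL$. This is the square of the isomorphism of Beilinson and Drinfeld \cite{BD} used in \cite{EFK2}.

Fix a $G[[t]]$-equivariant projective resolution $S^\lambda\to\overline{\Gr^\lambda}$ which is an isomorphism over $\Gr^\lambda$.

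\begin{Lemma}\label{canon}
The section $c_\lambda$ extends to a regular section of $K_{S^\lambda}^2\otimes\cL$.
\end{Lemma}

\begin{proof}
The variety $\overline{\Gr^\lambda}$ is normal and Gorenstein, with rational singularities \cite{Fa2,BD,Zhu}. Hence its singularities are canonical. The complement of $\Gr^\lambda$ has codimension at least two, so $c_\lambda$ trivializes $K^2\otimes\cL$ on all of $\overline{\Gr^\lambda}$. Its pullback to $S^\lambda$ is therefore regular.
\end{proof}

\subsection{Hecke operators}

Choose a formal coordinate at each point $x\in C$. A different choice rescales the operators below by constants. Let $\cH_{\lambda,x}$ be the stack of pairs of bundles $E,E'$, identified outside $x$, with relative position $\lambda$ at $x$. Let $p$ and $q$ send such a pair to $E$ and to $E'$. The fibers of $p$ are copies of $\Gr^\lambda$, and $\cL$ becomes $p^*\K\otimes q^*\K^{-1}$. So $|c_\lambda|\,q^*\psi$ is a section of $|K_p|^2\otimes p^*|\K|$, and one sets
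\[
H_{\lambda,x}\psi=p_*\big(|c_\lambda|\,q^*\psi\big).
\]
At first we use this formula only for $\psi\ge0$. Put $\lambda^*=-w_0\lambda$.

\begin{Lemma}\label{formal}
The following statements hold for nonnegative half-densities.
\begin{enumerate}
\item[(i)] $\int_X\psi_1\cdot H_{\lambda,x}\psi_2=\int_X H_{\lambda^*,x}\psi_1\cdot\psi_2$.
\item[(ii)] The operators $H_{\lambda,x}$ commute.
\item[(iii)] Let $H$ be a product of Hecke operators. There is a stack $\widetilde\cH$ with proper representable maps $p,q\colon\widetilde\cH\to\B$, where $p$ is smooth with connected fibers, and with the following property. For a chart $f\colon Y\to\B$ with a weight $\varphi$, the chart
\[
p\colon W=\widetilde\cH\times_{q,\B}Y\to\B
\]
carries a weight $\varphi_W$ such that
\begin{equation}\label{Hchart}
H(h\cdot f_*\varphi)=p_*(q^*h\cdot\varphi_W)
\end{equation}
for all Borel functions $h\ge0$ on $X$. In particular, $H$ preserves test half-densities.
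\end{enumerate}
\end{Lemma}

\begin{proof}
Parts (i) and (ii) are formal, cf.\ \cite{EFK2}. The residue pairing trivializes $K_p\otimes K_q$ by a section $\rho$, which is symmetric in $E,E'$ up to sign. Both sides of (i) equal $|Z(G)|$ times the integral of $p^*\psi_1\cdot q^*\psi_2\cdot|\rho|$ over $\cH_{\lambda,x}$.

For $x\ne y$, the two products of $H_{\lambda,x}$ and $H_{\lambda',y}$ integrate the same density over $\Gr^\lambda\times\Gr^{\lambda'}$. For $x=y$, the convolution variety is birational to $\Gr^{\lambda+\lambda'}$. Evaluating at $t^{\lambda+\lambda'}$ in a basis of root vectors gives $c_\lambda c_{\lambda'}=\pm c_{\lambda+\lambda'}$. So both products equal $H_{\lambda+\lambda',x}$.

For a single operator in (iii), let $\widetilde\cH$ be obtained from $\cH_{\lambda,x}$ by replacing the fibers of $p$ with $S^\lambda$. For a product, take the fiber product of these stacks, which classifies chains of modifications. Let $c$ be the product of the sections $c_\lambda$. It is regular by Lemma~\ref{canon}. The variety $W$ is smooth over $\widetilde\cH$ and proper over $Y$. Hence $\varphi_W=|c|\varphi$ is a weight, and \eqref{Hchart} is Tonelli's theorem.
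\end{proof}

\subsection{A filtration of the stack}

Call $d(E)=\dim H^0(C,\ad E)$ the {\it level} of $E$, and let $\B_m\subset\B$ be the open substack of bundles of level at most $m$. A cocharacter $\beta$ of $G$ defines a grading $\g=\bigoplus_j\g(j)$, and its centralizer $M$ is a Levi subgroup. We write $\g(j)_F$ for the vector bundle associated with an $M$-bundle $F$.

\begin{Lemma}\label{deep}
There is $m_0\ge0$ such that every bundle of level greater than $m_0$ is induced from an $M$-bundle $F$, for some $\beta\ne0$, where
\begin{equation}\label{vanish}
H^0(C,\g(j)_F)=0,\qquad H^1(C,\g(-j)_F)=0\qquad\text{for all } j>0 .
\end{equation}
\end{Lemma}

\begin{proof}
We use Harder--Narasimhan theory, as presented in \cite{DG}. Only finitely many Harder--Narasimhan types $\tau$ satisfy $\alpha_i(\tau)\le2g-2$ for all simple roots $\alpha_i$. The bundles of these types form a bounded family, so their levels are bounded by some $m_0$.

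If $d(E)>m_0$, then $\alpha_i(\tau)>2g-2$ for some $i$. Let $\beta$ be a negative multiple of the $i$-th fundamental coweight. The canonical reduction of $E$ induces a reduction to the maximal parabolic subgroup with nilradical $\bigoplus_{j>0}\g(-j)$. Let $F$ be its Levi quotient. For $j>0$, all Harder--Narasimhan slopes of $\g(-j)_F$ exceed $2g-2$, and $\g(j)_F$ is the dual bundle. This gives \eqref{vanish}. The vanishing of $H^1$ shows that the reduction is induced from $F$.
\end{proof}

Fix such an $m_0$.

\begin{Lemma}\label{cover}
\begin{enumerate}
\item[(i)] For each $x\in C$, all bundles in $\B_{m_0}$ are modifications of the trivial bundle at $x$ by points of a single projective subvariety $\Gr'\subset\Gr$.
\item[(ii)] There are a chart $\pi\colon U\to\B$ and a weight $\varphi_0$ such that every bundle in $\B_{m_0}$ is isomorphic to $\pi(u)$ for some $u$ with $\varphi_0(u)>0$.
\end{enumerate}
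\end{Lemma}

\begin{proof}
By Riemann--Roch, $d(E)\ge\sum_{\alpha>0}(\alpha(\tau)+1-g)$ when $\tau\neq0$, where the sum is over the positive roots not vanishing on $\tau$. So $\B_{m_0}$ contains finitely many types and is quasi-compact. Every $G$-bundle is trivial on $C\setminus x$ \cite{DS}. Hence $\B_{m_0}$ is covered by the constructible images of countably many projective subvarieties of $\Gr$. As $\C$ is uncountable, finitely many suffice, which gives (i).

Choose a chart $U$ whose image contains that of $\Gr'$. The map $\Gr'\times_\B U\to\Gr'$ is open and surjective, and $\Gr'$ is compact. So some compact subset of the source maps onto $\Gr'$. Take $\varphi_0$ positive on the image of this subset in $U$.
\end{proof}

For the rest of the paper we put
\[
\Phi=\pi_*\varphi_0 .
\]
This test half-density is positive at every point of $X$.

\section{Finiteness properties of test half-densities}\label{s3}

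\subsection{Contracting charts}

\begin{Lemma}\label{chart}
Let $d(E)=m>m_0$. There are a chart $f\colon N\to\B$ which is invariant under an action of $\C^\times$, an invariant morphism $N\to B$ to a smooth affine variety, and an invariant continuous map $N\to B$-proper ``radius'' as follows. Namely, there are a continuous function $r\colon N\to[0,\infty)$ and a continuous positive section $\nu$ of $|K_N|^2\otimes f^*|\K|^{-1}$ such that:
\begin{enumerate}
\item[(i)] $r(zn)=|z|r(n)$, the set $\{r\le1\}$ is proper over $B$, and $E\cong f(n_0)$ for some $n_0$ with $r(n_0)=0$;
\item[(ii)] the level is at most $m$ on $N$, at most $m-1$ on $\{r>0\}$, and positive on $\{r=0\}$;
\item[(iii)] $z^*\nu=|z|^w\nu$ for some $w>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take $\beta$, $M$, $F$ from Lemma~\ref{deep}, and let $P\supset M$ be the parabolic subgroup with Lie algebra $\bigoplus_{j\ge0}\g(j)$. Choose an affine chart $B$ of the stack of $M$-bundles around $F$. Shrink it so that \eqref{vanish} holds on $B$ and the induced $G$-bundles have level at most $m$.

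Let $N$ classify $P$-bundles whose Levi quotient is identified with a point of $B$. The vanishing of $H^0$ in \eqref{vanish} makes $N\to B$ an iterated torsor under the vector bundles $H^1(\g(j)_F)$, $j>0$. The vanishing of $H^1$ makes the induction map $f\colon N\to\B$ smooth. Conjugation by $\beta(z)$ defines an action of $\C^\times$ which preserves $f$. It contracts $N$ onto the copy of $B$ formed by the split bundles (cf.\ \cite{DG}). Let $h_i$ be homogeneous generators of $\C[N]$ over $\C[B]$, of degrees $n_i>0$, and put $r=\sum_i|h_i|^{1/n_i}$. This gives (i).

Let $E_P$ be a point of $N$ with Levi quotient $F'$. Its adjoint bundle $\g_{E_P}$ is filtered with quotients $\g(j)_{F'}$. So its level is at most $\sum_jh^0(\g(j)_{F'})\le m$. If equality holds, then every section of every quotient lifts. In particular, the central section $\beta$ of $\g(0)_{F'}$ lifts to a section with values in $\beta+\bigoplus_{j>0}\g(j)$. This affine space is $P/M$, so $E_P$ is split and $r=0$. Split bundles have the nonzero section $\beta$. This proves (ii).

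After shrinking $B$, choose homogeneous generators $\omega$ of $K_N$ and $\kappa$ of $f^*\K$, and put $\nu=|\omega|^2/|\kappa|$. The weights of $\omega$ and $\kappa$ can be computed on $B$. With $\chi_j=\chi(C,\g(j)_F)$, they are
\[
-\sum_{j>0}j\chi_j\qquad\text{and}\qquad\sum_{j>0}j(\chi_{-j}-\chi_j),
\]
respectively. Since $\g(j)_F$ and $\g(-j)_F$ are dual, Riemann--Roch gives
\[
w=-\sum_{j>0}j(\chi_j+\chi_{-j})=(2g-2)\sum_{j>0}j\dim\g(j)>0. \qedhere
\]
\end{proof}

\subsection{Twisted traces and lowering of the level}

Keep the notation of Lemma~\ref{chart}. Let $b\ge0$ be a continuous compactly supported function on $B$, positive at the image of $n_0$. For Borel functions $a\ge0$ on $N$ put
\[
T(a)=f_*(ab\nu).
\]
Let $a'(n)=a(2n)$, where $2n$ denotes the action of $2\in\C^\times$. Since $f$ is invariant, Lemma~\ref{chart}(iii) gives
\begin{equation}\label{twisted}
T(a')=\mu\,T(a),\qquad \mu=2^{-w}<1 .
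\end{equation}
By Lemma~\ref{chart}(ii), the set $\{r=0\}$ does not meet the fibers over $X$. Decomposing a ball into shells, we get for all $j\ge0$
\begin{equation}\label{geom}
T\big(1_{\{r\le2^{-j}\}}\big)=\frac{\mu^j}{1-\mu}\,T\big(1_{\{1/2<r\le1\}}\big).
\end{equation}
The closed shell on the right consists of bundles of level at most $m-1$.

\begin{Remark}
Adjoin to the functions on $N$ an invertible element $u$ with $uau^{-1}=a'$. Wherever it is finite, the functional $\sum_i a_iu^i\mapsto T(a_0)(E)$ is a twisted trace for the automorphism $u\mapsto\mu u$. This is the content of \eqref{twisted}. Formula \eqref{geom} is the analog of the reduction formula in \cite[Section~4.2.2]{ES}.
\end{Remark}

\begin{Proposition}\label{lower}
Let $\varphi$ be a weight on a chart $e\colon Y\to\B$.
\begin{enumerate}
\item[(i)] $e_*\varphi\le\const\cdot\Phi$.
\item[(ii)] For every $\varepsilon>0$ there is a decomposition $\varphi=\varphi'+\varphi''$ into weights, such that $\varphi'$ is supported over $\B_{m_0}$ and $e_*\varphi''\le\varepsilon\Phi$.
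\end{enumerate}
\end{Proposition}

\begin{proof}
We use induction on the maximal level $m$ on $\supp\varphi$. If $m\le m_0$, then (i) follows from Lemmas~\ref{change} and~\ref{cover}, and (ii) is trivial.

Let $m>m_0$. By a partition of unity and the induction hypothesis, we may assume that $\varphi$ is supported in a small neighborhood of a point of level $m$. Take the chart $N$ of Lemma~\ref{chart} at this point, and a weight $\varphi_1\le1_{\{r\le1\}}b\nu$ which is positive at $n_0$. Smooth maps are open. So we may assume that Lemma~\ref{change} applies to $\varphi$ and $\varphi_1$, giving a weight $\widetilde\varphi$ on $Y\times_\B N$.

The function $1_{\{1/2<r\le1\}}b\nu$ is bounded by a weight supported in $\{r>0\}$. By induction, its pushforward is at most $\const\cdot\Phi$. Now \eqref{geom} gives
\begin{equation}\label{tail}
T\big(1_{\{r\le2^{-j}\}}\big)\le\const\cdot\mu^j\,\Phi ,
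\end{equation}
with a constant independent of $j$. For $j=0$, this and Lemma~\ref{change} prove (i).

Let $A\subset\supp\varphi$ be the compact set of points of level $m$. By Lemma~\ref{chart}(ii), $r$ vanishes on the preimage of $A$ in $Y\times_\B N$. Since $\supp\widetilde\varphi$ is compact, $A$ has a neighborhood $O_j$ such that $r\le2^{-j}$ on the part of $\supp\widetilde\varphi$ over $O_j$. By Lemma~\ref{change} and \eqref{tail},
\[
e_*(1_{O_j}\varphi)\le\const\cdot\mu^j\,\Phi .
\]
Take $j$ so large that the right side is at most $\varepsilon\Phi/2$. Let $a\colon Y\to[0,1]$ be continuous, supported in $O_j$, and equal to $1$ near $A$. Then $e_*(a\varphi)\le\varepsilon\Phi/2$. The weight $(1-a)\varphi$ is supported over $\B_{m-1}$, so the induction hypothesis, applied with $\varepsilon/2$, proves (ii).
\end{proof}

\subsection{Square-integrability}

Proposition~\ref{lower} would be empty if $\Phi$ were infinite. Our first main result rules this out.

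\begin{Theorem}\label{L2}
Every test half-density belongs to $L^2(X)$.
\end{Theorem}

\begin{proof}
{\it Step 1: reduction to an order of vanishing.}
By a partition of unity we may consider an affine chart $f\colon Y\to\B$ with generators $\omega$ of $K_Y$ and $\kappa$ of $f^*\K$. Then $\varphi\le\const\cdot|\omega|^2/|\kappa|$. The smooth variety $Z=Y\times_\B Y$ has canonical bundle $(K_Y\boxtimes K_Y)\otimes\K^{-1}$. Let $\kappa_1,\kappa_2$ be the two pullbacks of $\kappa$ to $Z$, and put
\[
\theta=\frac{\omega\boxtimes\omega}{\kappa_1}\in\Gamma(Z,K_Z),\qquad
\Omega=\frac{\kappa_1}{\kappa_2}\,\theta^2\in\Gamma(Z,K_Z^2).
\]
By \eqref{pairing}, $\int_X(f_*\varphi)^2$ is bounded by a multiple of the integral of $|\Omega|$ over the preimage in $Z$ of a compact subset of $Y\times Y$.

Choose a smooth variety $\overline Z\supset Z$, proper over $Y\times Y$, in which the complement of $Z$ is a divisor. It suffices to show that $\ord_D\Omega\ge0$ for every component $D$ of this divisor.

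\smallskip
{\it Step 2: a generic arc.}
Take \'etale coordinates $z_0,\dots,z_s$ at a general point of $D$, with $D=\{z_0=0\}$. Let $k$ be an algebraic closure of the field generated over $\C$ by indeterminates $u_{in}$, where $0\le i\le s$ and $n\ge0$. Put $R=k[[t]]$ and $\mathbb K=k((t))$. Let $\gamma\colon\operatorname{Spec}R\to\overline Z$ be an arc through the generic point of $D$ with
\[
z_0=t\sum_nu_{0n}t^n,\qquad z_i=\sum_nu_{in}t^n\quad(i\ge1).
\]
Its $\mathbb K$-point lies over a generic point of $Z$. Let $V$ be the tangent space of $Z$ at this $\mathbb K$-point, and let $\Lambda\subset V$ be the lattice with basis $t\partial_{z_0},\partial_{z_1},\dots,\partial_{z_s}$. The value of $\Omega$ on this basis has $t$-adic order $\ord_D\Omega+2$.

Each derivation $\partial=\partial/\partial u_{in}$ of $k$ acts on $R$ coefficientwise and so defines a vector $\partial\gamma\in V$. This vector is $t^n$ times the $i$-th basis vector of $\Lambda$. Thus the $k$-span of these vectors is $t$-adically dense in $\Lambda$.

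The arc gives two points $y_1,y_2\in Y(R)$, and hence two bundles $E_1,E_2$ on $C_R$, identified over $C_{\mathbb K}$. Let $\fa_i$ be the $t$-adic completion of $\ad E_i$, regarded as a sheaf on $C_k$. Put $\fa=\fa_1[t^{-1}]=\fa_2[t^{-1}]$. The bundle on $C_{\mathbb K}$ is regularly stable, so $H^0(\fa)=0$. Let $T_i=y_i^*T_Y$. The Kodaira--Spencer maps $\mathrm{ks}_i\colon T_i\to H^1(\fa_i)$ are onto, since $f$ is smooth. We have an exact sequence
\begin{equation}\label{tangent}
0\to V\to(T_1\oplus T_2)[t^{-1}]\xrightarrow{\ \mathrm{ks}_1-\mathrm{ks}_2\ }H^1(\fa)\to0 .
\end{equation}

\smallskip
{\it Step 3: a curve in a Schubert variety.}
Let $\lambda$ be the relative position of $E_1$ with respect to $E_2$ at the generic point of $C_k$, taken in the variable $t$. Suppose $\lambda=0$. Then the isomorphism of $E_1$ and $E_2$ is regular in codimension one, so it extends to $C_R$. The arc would then lie in $Z$, which it does not. Hence $\lambda\ne0$, and $\ell:=\ell(\lambda)\ge1$.

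The bundle $E_1$ defines a section $\sigma$ of the fibration over $C_k$ with fiber $\overline{\Gr^\lambda}$ associated with the $G[[t]]$-torsor $E_2$. Generically $\sigma$ lies in $\Gr^\lambda$. So it lifts to a section $\widetilde\sigma$ of the associated fibration with fiber $S^\lambda$. Let $\mathcal N=\widetilde\sigma^*T_{S^\lambda}$, a vector bundle of rank $\ell$ on $C_k$.

Choose $\fc=t^n\fa_2\subset\fa_1\cap\fa_2$, with $n\gg0$. The bundles $\fa_1/\fc$ and $\fa_2/\fc$ on $C_k$ have equal rank. So
\[
\delta:=\deg\sigma^*\cL=\chi(\fa_2/\fc)-\chi(\fa_1/\fc).
\]
By Lemma~\ref{canon}, the line bundle $(\det\mathcal N)^{-2}\otimes\sigma^*\cL$ has a nonzero section. Hence $2\deg\mathcal N\le\delta$, and Riemann--Roch gives
\begin{equation}\label{RR}
\delta-2\chi(\mathcal N)\ge2\ell(g-1).
\end{equation}

The differential of $S^\lambda\to\Gr$ embeds $\mathcal N$ into $\sigma^*T_\Gr=\fa/\fa_1$. Let $\fb\subset\fa$ be the preimage of $\mathcal N$. By $G[[t]]$-equivariance, $\fb$ contains $\fa_1+\fa_2$. The two sheaves agree generically, so the quotient has finite length. It follows that $T_1\oplus T_2\to H^1(\fb)$ is onto. Denote its kernel by $\Lambda'$. This is a $k$-subspace of $V$ which contains a lattice and is commensurable with it.

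\smallskip
{\it Step 4: the inclusion $\Lambda\subset\Lambda'$.}
By density, it suffices to show that $\partial\gamma\in\Lambda'$ for each derivation $\partial$ as above. Extend $\partial$ to $\mathcal O_{C_k}=\mathcal O_C\otimes k$, trivially on $\mathcal O_C$. Trivialize the completions of $E_1$ and $E_2$ over an affine open cover $\{O_j\}$ of $C_k$. The trivializations give local lifts $\nabla^1_j$ and $\nabla^2_j$ of $\partial$ to $E_1$ and $E_2$.

The cocycle $\nabla^i_j-\nabla^i_{j'}$ represents $\mathrm{ks}_i(\partial y_i)$, up to a sign which is the same for both $i$. So the difference of the two cocycles is the coboundary of the cochain
\[
\xi_j=\nabla^1_j-\nabla^2_j\in\fa(O_j).
\]
In the chosen trivializations, the isomorphism $E_1\to E_2$ is given by loops $h_j$, the section $\sigma$ is $h_jG[[t]]$, and $\xi_j=-(\partial h_j)h_j^{-1}$. Thus the class of $\xi_j$ in $\fa/\fa_1$ is $-\partial\sigma$. This is the image of the section $-\partial\widetilde\sigma$ of $\mathcal N$. Hence $\xi_j\in\fb(O_j)$, as required.

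\smallskip
{\it Step 5: an index count.}
Let $V'$ be a finite-dimensional $\mathbb K$-space with a volume form. Let $\iota\colon Q\to V'$ be a $k$-linear map with finite-dimensional kernel and with image commensurable with a lattice. Put
\[
v(Q)=\dim_k\ker\iota+[\iota(Q):L],
\]
where $L$ is a lattice of unit volume and the bracket is the relative dimension over $k$. This index is additive in exact sequences. For a lattice $Q$, the number $-v(Q)$ is the order of the volume form on a basis of $Q$.

Equip the three terms of \eqref{tangent} with the volume forms $\theta$, $\omega\boxtimes\omega$ and $\kappa_1$. Then $v(T_1\oplus T_2)=0$. Also $v(H^1(\fa_1))=0$, because $\kappa_1$ generates $\det R\Gamma(\fa_1)$. The exact sequence
\[
0\to H^0(\mathcal N)\to H^1(\fa_1)\to H^1(\fb)\to H^1(\mathcal N)\to0
\]
gives $v(H^1(\fb))=-\chi(\mathcal N)$. Hence
\[
v(\Lambda)\le v(\Lambda')=\chi(\mathcal N).
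\]

In the same way, $v(H^1(\fa_i))=v(H^1(\fc))-\chi(\fa_i/\fc)$, so $v(H^1(\fa_2))=-\delta$. With respect to $\kappa_2$ this last index is zero. Therefore $\kappa_1/\kappa_2$ has order $\delta$ along $\gamma$. Using \eqref{RR}, we conclude that
\[
\ord_D\Omega+2=\delta-2v(\Lambda)\ge\delta-2\chi(\mathcal N)\ge2\ell(g-1)\ge2 . \qedhere
\]
\end{proof}

\section{The spectrum of Hecke operators}\label{s4}

\subsection{Boundedness}

By Theorem~\ref{L2}, $\mathfrak m=\Phi^2$ is a finite measure on $X$. Multiplication by $\Phi$ identifies $L^2(\mathfrak m)$ with $L^2(X)$. For a product $H$ of Hecke operators, put $\widehat H=\Phi^{-1}H\Phi$.

\begin{Proposition}\label{bounded}
The operator $\widehat H$ is bounded on $L^1(\mathfrak m)$, $L^2(\mathfrak m)$ and $L^\infty(\mathfrak m)$. The $H_{\lambda,x}$ are commuting bounded normal operators on $L^2(X)$, and the adjoint of $H_{\lambda,x}$ is $H_{\lambda^*,x}$.
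\end{Proposition}

\begin{proof}
By Lemma~\ref{formal}(iii), $H\Phi$ is a test half-density. So $H\Phi\le\const\cdot\Phi$ by Proposition~\ref{lower}(i). As $H$ preserves positivity, $\widehat H$ is bounded on $L^\infty$. The same applies to the transposed product, so $\widehat H$ is bounded on $L^1$ by Lemma~\ref{formal}(i).

For any operator $S$ given by a nonnegative kernel, the Cauchy--Schwarz inequality gives the Schur bound
\begin{equation}\label{schur}
\|S\|_{L^2}^2\le\|S\|_{L^1}\|S\|_{L^\infty}.
\end{equation}
So $\widehat H$ is bounded on $L^2$. The remaining claims follow from Lemma~\ref{formal}(i),(ii).
\end{proof}

In particular, for every $\psi\in L^2(X)$ the integral defining $H_{\lambda,x}\psi$ converges absolutely almost everywhere.

\subsection{Compactness}

Fix $x\in C$ and $\lambda\ne0$, and put $A=H_{\lambda^*,x}H_{\lambda,x}$. Let $\widetilde\cH$ be the stack of chains attached to $A^n$ by Lemma~\ref{formal}(iii).

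\begin{Lemma}\label{dominant}
If $n$ is large, then for every $E\in\B_{m_0}$ the map $q\colon p^{-1}(E)\to\B$ is smooth, with values in $X$, on a dense open subset of $p^{-1}(E)$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{cover}(i), any two bundles in $\B_{m_0}$ are modifications of each other at $x$, with relative position in a fixed finite set. If they lie in the same component of $\B$, this relative position is in the coroot lattice, since $\pi_0(\Gr)=\pi_0(\B)=\pi_1(G)$.

The coweight $\lambda+\lambda^*$ is nonzero, dominant, and in the coroot lattice. As $G$ is simple, all its coefficients in the basis of simple coroots are positive. So for large $n$ the above relative positions are all at most $n(\lambda+\lambda^*)$.

The smooth irreducible variety $p^{-1}(E)$ maps onto $\overline{\Gr^{n(\lambda+\lambda^*)}}$. Hence $q$ reaches every regularly stable bundle in the component of $E$. The lemma follows from generic smoothness.
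\end{proof}

Fix such an $n$.

\begin{Proposition}\label{split}
For every $\varepsilon>0$ we can write $\widehat A^{\,n}=S'+S''$, where $S'$ and $S''$ have nonnegative kernels, $S'$ is bounded from $L^1(\mathfrak m)$ to $L^\infty(\mathfrak m)$, and $\|S''\|_{L^\infty}\le\varepsilon$.
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{formal}(iii) to $A^n$ and $\Phi=\pi_*\varphi_0$. We get a chart $p\colon W\to\B$ and a weight $\varphi_W$ with
\[
\widehat A^{\,n}h=\Phi^{-1}p_*(q^*h\cdot\varphi_W).
\]
Any decomposition of $\varphi_W$ into weights decomposes this operator. A summand $\varphi$ with $p_*\varphi\le\varepsilon\Phi$ gives an operator of norm at most $\varepsilon$ on $L^\infty$.

By Proposition~\ref{lower}(ii), write $\varphi_W=\varphi'+\varphi''$, with $\varphi'$ supported over $\B_{m_0}$ and $p_*\varphi''\le\varepsilon\Phi/2$. Lemma~\ref{change} lifts $\varphi'$ to a weight $\widetilde\varphi$ on $W\times_{p,\B}U$, supported over $\{\varphi_0>0\}$.

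Let $\Sigma\subset W$ be the closed subvariety where either $q$ is not regularly stable or $(p,q)\colon W\to\B\times\B$ is not smooth. Since $W\to\widetilde\cH$ is smooth, Lemma~\ref{dominant} shows that $\Sigma$ has measure zero in $W_E$ for {\it every} $E\in\B_{m_0}$.

Choose continuous functions $a_j\colon W\to[0,1]$, each equal to $1$ near $\Sigma$, which decrease pointwise to $1_\Sigma$. The sections $\pr_{U*}(a_j\widetilde\varphi)$ are continuous and are supported in a fixed compact subset of $\{\varphi_0>0\}$. They decrease pointwise to zero. By Dini's theorem they are at most $\varepsilon\varphi_0/2$ for large $j$. For such $j$,
\[
p_*(a_j\varphi')\le\varepsilon\Phi/2 .
\]

Let $S''$ be the operator given by $\varphi''+a_j\varphi'$, and $S'$ the one given by $(1-a_j)\varphi'$. Then $\|S''\|_{L^\infty}\le\varepsilon$. Near the support of $(1-a_j)\widetilde\varphi$, the map $(\pr_U,q)$ is a submersion to $U\times X$. So the pushforward of $(1-a_j)\widetilde\varphi$ under this map is a continuous kernel $\mathbf k(u,E')$ with compact support in $\{\varphi_0>0\}\times X$. We have
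\[
S'h=\Phi^{-1}\,\pi_*\Big(u\mapsto\int_X\mathbf k(u,E')\,h(E')\Big).
\]
Since $\Phi$ is positive and lower semicontinuous, $\mathbf k(u,E')\le\const\cdot\varphi_0(u)\,\Phi(E')^2$. Therefore $|S'h|\le\const\cdot\int_X|h|\,d\mathfrak m$.
\end{proof}

We obtain our second main result.

\begin{Theorem}\label{compact}
Let $G$ be a connected simple complex group, and let $C$ have genus $g\ge2$. Then the Hecke operators $H_{\lambda,x}$, $\lambda\ne0$, are commuting compact normal operators on $L^2(X)$.
\end{Theorem}

\begin{proof}
By Proposition~\ref{bounded}, only compactness remains to be shown. In Proposition~\ref{split}, the operator $S'$ has a bounded kernel and $\mathfrak m$ is finite. So $S'$ is Hilbert--Schmidt. The kernel of $S''$ is dominated by that of $\widehat A^{\,n}$. So \eqref{schur} gives
\[
\|S''\|_{L^2}^2\le\varepsilon\,\|\widehat A^{\,n}\|_{L^1}.
\]
Thus $A^n$ is a norm limit of compact operators. Since $A$ is self-adjoint, it is compact. Since $A$ is the product of $H_{\lambda,x}$ with its adjoint, $H_{\lambda,x}$ is compact.
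\end{proof}

\begin{Corollary}
If $\lambda\neq 0$, every eigenvector $\psi\in L^2(X)$ of $H_{\lambda,x}$ with nonzero eigenvalue satisfies $|\psi|\le\const\cdot\Phi$.
\end{Corollary}

\begin{proof}
By normality, $h=\psi/\Phi$ satisfies $\widehat A^{\,n}h=sh$ for some $s>0$. Choose $\varepsilon$ so small that $S''$ has norm less than $s$ on both $L^2$ and $L^\infty$. Then $h=(s-S'')^{-1}S'h$, which lies in $L^\infty$.
\end{proof}

\subsection{The case $G=\PGL_n$}

Let $G=\PGL_n$, and let $H_x$ be the Hecke operator given by subsheaves of colength one at $x$. We will use Harish-Chandra's limit formula \cite{HC}, in the following form: {\it if all regular semisimple orbital integrals of $F\in C_c^\infty(\mathfrak{gl}_n(\C))$ vanish, then $F(0)=0$.}

\begin{Proposition}\label{kernel}
Let $\Delta\subset C$ be a coordinate disc. If $\psi\in L^2(X)$ and $H_x\psi=0$ for all $x\in\Delta$, then $\psi=0$.
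\end{Proposition}

\begin{proof}
By Theorem~\ref{L2} and \eqref{pairing}, the pullback of $\psi$ to any chart is locally integrable. Let $z$ be the coordinate on $\Delta$, vanishing at $x_0$. Let $f\colon Y\to\B$ be a chart which comes from a chart of the stack of vector bundles of rank $n$. Such charts cover $\B$.

Let $p\colon Q\to Y$ classify subsheaves $E'\subset E_y$ for which $\tau=E_y/E'$ has length $n$ and is supported in $\Delta$. This is an analytic open subset of a relative Quot scheme. It is smooth over $Y$, with relative tangent space $\Hom(E',\tau)$. Let $q\colon Q\to\B$ be given by $E'$, and let $s\colon Q\to\operatorname{Sym}^n\Delta$ be the support map. The map $(p,s)$ is proper.

Write $E=E_y$. We have
\[
p^*\K\otimes q^*\K^{-1}=\det\RHom(E,E)\otimes\det\RHom(E',E')^{-1}
=\det\RHom(E,\tau)\otimes\det\RHom(\tau,E').
\]
The complex $\RHom(\tau,\tau)$ is the commutator with $z$ on the endomorphisms of $H^0(\tau)$, so its determinant is trivial. Hence the first factor is $\det\Hom(E',\tau)$. By Serre duality and the trivialization $dz$, so is the second. We obtain a nowhere vanishing holomorphic section $\Theta$ of $K_{Q/Y}^2\otimes p^*\K\otimes q^*\K^{-1}$.

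For a smooth weight $\varphi$ on $Y$, consider the locally integrable density
\[
\xi=q^*\psi\cdot|\Theta|\cdot p^*\varphi
\]
on $Q$. Over a reduced divisor $x_1+\dots+x_n$, the fiber of $s$ is a $(\mathbb P^{n-1})^n$-bundle over $Y$. It is the space of chains for $H_{x_1}\cdots H_{x_n}$. On it, $\Theta$ differs from the section defining this operator by an invertible function, which must be constant along the compact fibers. Since $H_{x_1}\cdots H_{x_n}\psi=0$, Fubini's theorem gives $s_*\xi=0$.

Let $\widetilde Q\to Q$ be the $\mathrm{GL}_n$-torsor of bases of $H^0(\tau)$. Multiplication by $z$ defines a map $\mathbf A\colon\widetilde Q\to\mathfrak{gl}_n$, whose characteristic polynomial is $s$. The map
\[
(q,\mathbf A)\colon\widetilde Q\to\B\times\mathfrak{gl}_n
\]
is smooth, because $E$ is an extension of $\tau$ by $E'$ and $\operatorname{Ext}^2$ vanishes on a curve.

Choose a smooth nonnegative density $\eta$ along the fibers of $\widetilde Q\to Q$, with fiber integral $1$ and with support proper over $Q$. Choose a smooth compactly supported function $a\ge0$ on $\operatorname{Sym}^n\Delta$ with $a(nx_0)=1$. Write
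\[
\mathbf A_*\big(s^*a\cdot\eta\,\xi\big)=F(\mathbf A)\,|d\mathbf A|^2 .
\]
The function $F$ has compact support, and it is smooth. Indeed, $(q,\mathbf A)$ is smooth, so after lifting to a chart as in Lemma~\ref{change}, $F(\mathbf A)$ is the integral of $\psi$ against a compactly supported kernel which is smooth in all variables.

The pushforward of $F\,|d\mathbf A|^2$ under the characteristic polynomial is $a\cdot s_*\xi=0$. So all regular semisimple orbital integrals of $F$ vanish, and $F(0)=0$.

On the other hand, $\mathbf A=0$ means that $E'=E(-x_0)$, which is the same $\PGL_n$-bundle as $E$. So $\mathbf A^{-1}(0)$ is a $\mathrm{GL}_n$-torsor over $Y$ on which $q$ coincides with $f\circ p$. Hence
\[
0=F(0)=\int_Y f^*\psi\cdot\varphi\cdot\rho,
\]
where $\rho$ is a positive smooth function independent of $\varphi$. As $\varphi$ is arbitrary, $f^*\psi=0$.
\end{proof}

\begin{Theorem}\label{pgl}
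Conjecture~\ref{conj} holds for $G=\PGL_n$ and every smooth connected projective complex curve of genus $g\ge2$. Consequently, $L^2(X)$ is the Hilbert direct sum of the joint eigenspaces of the Hecke operators, and all these eigenspaces are finite dimensional.
\end{Theorem}

\begin{proof}
The first statement is Theorem~\ref{compact} together with Proposition~\ref{kernel}. The second is the spectral theorem for a commuting family of compact normal operators with zero common kernel.
\end{proof}

\end{document}
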